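# The classical complexity of low-rank quantum singular value transformation

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be Hermitian with $\|A\|\le1$ and $\|A\|_F\le F$, and let $p$ be a bounded polynomial of degree $d$. Bakshi and Tang asked how large the quantum speedup is for computing $p(A)b$, and gave a classical algorithm with running time $\tilde O(d^{11}F^4/\varepsilon^2)$. We improve this to $\tilde O(d^4F^4/\varepsilon^2)$ and prove a matching lower bound under sampling and query access. We also give upper and lower bounds, matching up to logarithms, for sampling from $p(A)b$ and for estimating $u^*p(A)b$. The algorithms use the stochastic momentum recurrence that De Sa, He, Mitliagkas, Ré and Xu analysed for PCA.

## 1. Introduction

### The problem

Throughout, $A$ is Hermitian, $\|A\|\le1$, and $F\ge\max(1,\|A\|_F)$ is known. The vectors $b,u$ have unit norm. The complex polynomial $p$ has degree at most $d$, where $d\ge2$, and $|p|\le1$ on $[-1,1]$. We call $p$ *interior* if $|p|\le1$ on $[-2,2]$. Put $y=p(A)b$.

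*Sampling and query (SQ) access* to a vector $v$ provides its entries, its norm, and samples $i$ with probability $|v_i|^2/\|v\|^2$. We have SQ access to $b$, to $u$, to each column of $A$, and to the vector of column norms. This is the standard classical analogue of quantum RAM [T19], and it can be built in linear time. Queries and exact arithmetic have unit cost.

We consider three tasks.

- **Entries.** Fix a vector $\hat y$ with $\|\hat y-y\|\le\varepsilon$ with probability $0.9$, and answer queries to its entries. The cost is the set-up plus one query.
- **Sampling.** Given that $\|y\|\ge\gamma$, output an index whose law is within total variation distance $\delta$ of $(|y_i|^2/\|y\|^2)_i$.
- **Overlap.** Estimate $u^*y$ to error $\varepsilon$ with probability $0.9$.

The notation $\tilde O$ hides powers of logarithms of $d,F,1/\varepsilon,1/\delta,1/\gamma$, and never depends on the dimension. The letters $C,c$ denote positive absolute constants.

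### Previous results

Chia, Gilyén, Li, Lin, Tang and Wang [C+20] computed a description of $\hat y$ in time $\tilde O(d^{22}F^6/\varepsilon^6)$. The best general bound I know is that of Bakshi and Tang [BT24]: $\tilde O(d^{11}F^4/\varepsilon^2)$ after linear-time preprocessing, or $\tilde O(d^{12}F^4/\varepsilon^4)$ from SQ access alone. They obtain samples and overlaps from this description. They pose the size of the quantum–classical gap as their central question, and note that their techniques cannot go below $d^5$.

Mande and Shao [MS25] proved lower bounds quadratic in $F$. Chakrabarti, Herman, Kim and Ozgul [CHKO26] recently proved $\Omega(F^4/\log F)$ for sampling, at fixed condition number and fixed error. They explicitly do not cover scalar quantities such as quadratic forms.

### New results

**Theorem 1.** The running times below are achievable. For $F\ge2$ and $\varepsilon,\delta,\gamma\le c$, every randomized algorithm needs the stated number of SQ queries in the worst case.

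| Task | Time | Queries needed |
|---|---|---|
| Entries | $\tilde O(d^4F^4/\varepsilon^2)$ | $\Omega(d^4F^4/\varepsilon^2)$ |
| Sampling | $\tilde O(d^4F^4/(\delta\gamma^2))$ | $\Omega\big(d^4F^4/(\delta\gamma^2\log(dF/\delta))\big)$ |
| Overlap | $\tilde O(d^4F^4+d^4F^2/\varepsilon^2)$ | $\Omega(d^4F^4/\log^{18}(dF)+d^4F^2/\varepsilon^2)$ |
| Overlap, interior $p$ | $\tilde O(d^4F^4+d^2F^2/\varepsilon^2)$ | $\Omega(d^4F^4/\log^{18}(dF)+d^2F^2/\varepsilon^2)$ |

The first term of each overlap lower bound requires $d\ge C\log^4(dF)$. The lower bounds for entries and sampling hold even for interior $p$. For entries, the output has the form $\hat y=x_0b+Ax$, where $x$ has $\tilde O(d^2F^2/\varepsilon^2)$ nonzeros.

The quantum benchmark in [BT24] applies a bounded polynomial to $A/2$, which is the interior case. Put $q=dF$. Up to logarithms, an overlap costs $q/\varepsilon$ quantum queries and $q^4+q^2/\varepsilon^2$ classical queries. For constant $\gamma$, a sample costs $q$ quantum queries and $q^4/\delta$ classical queries.

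The exponent $11$ also drops to $4$ in the applications of [BT24]. For example, computing $e^{itA}b$ for $t\ge1$ takes time $\tilde O(t^4F^4/\varepsilon^2)$. The singular value threshold at $\sigma$ used in recommendation systems takes time $\tilde O(F^4/(\sigma^4\varepsilon^2))$. Rectangular matrices are handled by Hermitian dilation, given SQ access to both rows and columns.

### The method

De Sa et al. [DHMRX17] study $w_{t+1}=A_tw_t-\beta w_{t-1}$, with a fresh unbiased estimate $A_t$ at every step. They bound its covariance using squares of Chebyshev polynomials $U_k$ of the second kind. The errors of different steps then add in mean square.

We use this idea with $\beta=1$, where the recurrence oscillates instead of converging (Section 3). Two further ingredients make the steps cheap. One is an unbiased sparsifier that detects cancellation (Section 2). The other is a decomposition of $p$ that lets the recurrence discard old samples (Section 4).

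## 2. An unbiased sparsifier

A *representation* of $z$ is a list $z=\sum_jc_jv_j$, where each $v_j$ is $b$ or a normalized column of $A$. Its *weight* is $\Lambda(z)=\sum_j|c_j|$. For a sparse vector $\xi$, the vector $A\xi$ has a representation of weight
$$|\xi|_A=\sum_i|\xi_i|\,\|Ae_i\|.$$

Fix a positive $\Gamma\ge\Lambda(z)$ and a power of two $m$. Let $V$ equal $(c_j/|c_j|)v_j$ with probability $|c_j|/\Gamma$, and $0$ otherwise. Then $\mathbb EV=z/\Gamma$. After building an alias table in time linear in the list, we can draw $V$ in constant time. Let $S_j$ be the average of the first $2^j$ independent copies $V_1,V_2,\dots$, which are drawn only when needed.

A **trial** is the following multilevel version of the rejection sampler of [T19].

1. Draw $V_1$. If it is zero, the trial dies. Otherwise sample $i$ with probability $|V_1(i)|^2$.
2. For $j=1,\dots,\log_2m$, let $l=S_{j-1}(i)$, and let $r$ be the average $i$th entry of the next $2^{j-1}$ copies. Survive with probability $|l+r|^2/(2|l|^2+2|r|^2)$.
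3. A surviving trial returns $X=\Gamma e_i/\overline{S(i)}$, where $S=S_{\log_2m}$. A dead trial returns $X=0$.

**Lemma 2.**

(a) The trial survives with index $i$ with probability $|z_i|^2/\Gamma^2+\nu_i$, where $\nu_i\ge0$ and $\sum_i\nu_i\le1/m$.

(b) $\mathbb EX=z$ and $\mathbb EXX^*\preceq\Gamma^2I$.

(c) $(\mathbb E|X|_A)^2\le F^2(\|z\|^2+\Gamma^2/m)$ and $\mathbb E|X|_A^2\le F^2\Gamma^2$.

(d) The trial draws at most $m$ copies of $V$, and at most $1+\log_2m+m\|z\|^2/\Gamma^2$ in expectation.

*Proof.* We claim that for every function $\phi$,
$$\mathbb E\big[\mathbf 1\{\text{alive at level }j\text{ with index }i\}\,\phi(S_j(i))\big]=\mathbb E\big[|S_j(i)|^2\phi(S_j(i))\big].\tag{1}$$
This is clear for $j=0$. By induction, the left side at level $j$ is
$$\mathbb E\left[|l|^2\,\frac{|l+r|^2}{2|l|^2+2|r|^2}\;\phi\Big(\frac{l+r}2\Big)\right],$$
where $l,r$ are independent copies of $S_{j-1}(i)$ and $0/0=0$. Averaging with the same expression with $l$ and $r$ exchanged proves (1).

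We have $\mathbb E|S_j(i)|^2=|z_i|^2/\Gamma^2+2^{-j}\operatorname{Var}V(i)$, and $\sum_i\operatorname{Var}V(i)\le1$. This gives (a). It also shows that level $j$ is survived with probability at most $\|z\|^2/\Gamma^2+2^{-j}$. The next level draws $2^j$ copies, so (d) follows by summing.

By (1),
$$\mathbb EX(i)=z_i,\qquad \mathbb E|X(i)|^2\le\Gamma^2,\qquad \mathbb E|X(i)|=\Gamma\,\mathbb E|S(i)|.$$
Since $X$ has at most one nonzero entry, the first two facts give (b) and the second part of (c). The third gives $\mathbb E|X|_A\le\Gamma F(\mathbb E\|S\|^2)^{1/2}$ by Cauchy–Schwarz, which is the first part of (c). ∎

## 3. The stochastic Chebyshev recurrence

Let $g(x)=\sum_{t=0}^La_tT_t(x/2)$, where $T_t$ is the Chebyshev polynomial of the first kind. A **block** for $g$ with input $z$ computes
$$w_0=z,\qquad w_1=\tfrac12A\xi_0,\qquad w_{t+1}=A\xi_t-w_{t-1},$$
and outputs $z'=\sum_ta_tw_t$. Here $\xi_t$ is a sparse estimate of $w_t$. For $0\le t<L$, define
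$$r_t(x)=\sum_{k>t}a_kU_{k-1-t}(x/2),$$
with an additional factor $1/2$ when $t=0$.

**Lemma 3.** For any vectors $\xi_t$,
$$z'=g(A)z+\sum_tr_t(A)A(\xi_t-w_t),\tag{2}$$
$$z'=g(0)z+\sum_tr_t(0)A\xi_t.\tag{3}$$
If $|g|\le1$ on $[-2,2]$, then
$$\sum_t|r_t(x)|^2\le CL\qquad(|x|\le1).\tag{4}$$
If also $|xg(x)|\le\lambda$ on $[-2,2]$ and $L\lambda\ge1$, then
$$x^2\sum_t|r_t(x)|^2\le CL\lambda^2\qquad(|x|\le1).\tag{5}$$

*Proof.* In the recurrence $w_{t+1}=Bw_t-w_{t-1}$, adding $f$ to $w_{t+1}$ adds $U_{k-1-t}(B/2)f$ to $w_k$. Taking $B=A$ gives (2), and taking $B=0$ gives (3).

Apply (2) to the scalars $A=x\ne0$ and $z=1$, with $\xi_t=(x'/x)w_t$. Then $w_t=T_t(x'/2)$, so
$$g[x,x']:=\frac{g(x)-g(x')}{x-x'}=\sum_tr_t(x)T_t(x'/2).$$
This polynomial identity also holds at $x=0$. By Parseval's identity,
$$\sum_t|r_t(x)|^2\le\frac2\pi\int_0^\pi|g[x,2\cos\theta]|^2\,d\theta.$$
Let $|x|\le1$. For $|x'|\ge3/2$ we have $|g[x,x']|\le4$. For $|x'|\le3/2$, Bernstein's inequality gives $|g[x,x']|\le\min(CL,2/|x-x'|)$, and $|d\theta|\le|dx'|$. The integral is therefore $O(L)$, proving (4).

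For (5), put $f(x)=xg(x)$, so that $x\,g[x,x']=f[x,x']-g(x')$. By the preceding estimate, the first term has squared integral $O(L\lambda^2)$. Since $|g(x')|\le\min(1,\lambda/|x'|)$, the second has squared integral $O(\lambda)=O(L\lambda^2)$. ∎

By (3), a block with $g(0)=0$ removes its input from the representation of its output. Such blocks can be composed without the weight accumulating.

A **chain** consists of polynomials $h,g$ and $P(\zeta)=\sum_{j<M}c_j\zeta^j$, and parameters $L,\lambda,\kappa$, such that:

- $h$ and $g$ have degree at most $L$, with $g(0)=0$ and $L\lambda\ge1$;
- $|h(x)|,|g(x)|\le\min(1,\lambda/|x|)$ on $[-2,2]$;
- each tail $P_j(\zeta)=\sum_{i\ge j}c_i\zeta^{i-j}$ satisfies $|P_j|\le\kappa$ on the unit disc.

Its *value* is the polynomial $h\cdot(P\circ g)$, and its *length* is $N=ML$.

**Proposition 4.** For any chain and any $s\ge1$, we can compute a representation of a random vector $Y$ with $\mathbb EY=h(A)P(g(A))b$ and
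$$\mathbb E\|Y-\mathbb EY\|^2\le\frac{C\kappa^2}s,\qquad \operatorname{Cov}Y\preceq\frac{C\kappa^2\lambda^2}{sF^2}I,\qquad \mathbb E\Lambda(Y)^2\le C\kappa^2NLF^2.$$
Except with probability $2/s$, this takes time $O(s(NL)^2F^4\log(2LF))$.

*Proof.* Choose a power of two $m\in[C_1L^2F^2,2C_1L^2F^2]$ and put $R=\lceil C_2sNF^2m\rceil$, for large constants $C_1,C_2$.

Let $z_0$ be the output of a block for $h$ on $b$. For $1\le j<M$, let $z_j$ be the output of a block for $g$ on $z_{j-1}$. Return $Y=\sum_jc_jz_j$. In each of the $N$ steps, $\xi$ is the average of $R$ fresh trials on the current $w$, with $\Gamma^2=\max(\Lambda(w)^2,m)$.

Represent block outputs by (3). Represent each $w_t$ by (3) applied to the polynomial $T_t(x/2)$. Call all these vectors *states*. We show by induction in time that every state $w$ satisfies
$$\|\mathbb Ew\|\le1,\qquad \mathbb E\|w-\mathbb Ew\|^2\le1/s,\qquad \mathbb E\Lambda(w)^2\le m.\tag{6}$$

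*Mean and variance.* Number the steps consecutively across blocks. The errors $\Delta_t=\xi_t-w_t$ are martingale differences. At earlier steps, (6) gives $\mathbb E\Gamma^2\le2m$. Hence Lemma 2(b) gives $\mathbb E\Delta_t\Delta_t^*\preceq(2m/R)I$.

Iterating (2) expresses the current state as
$$w=\phi(A)b+\sum_t\rho_t(A)A\Delta_t.$$
Here $|\phi|\le1$ on $[-1,1]$, and each $\rho_t$ is an $r_t$ from its own block times a fixed polynomial bounded by $1$. By (4), $\sum_t|\rho_t|^2\le CN$ on $[-1,1]$. Orthogonality of martingale differences gives
$$\operatorname{Cov}w\preceq\frac{2m}R\,A^2\sum_t|\rho_t|^2(A)\preceq\frac{CNm}R\,A^2.\tag{7}$$
The trace is at most $1/s$ when $C_2$ is large, and $\mathbb Ew=\phi(A)b$. This proves the first two parts of (6).

*Weight.* At earlier steps, Lemma 2(c) gives
$$\mathbb E|\xi_t|_A^2\le F^2\,\mathbb E\big[\|w_t\|^2+\Gamma^2/m+\Gamma^2/R\big]\le6F^2.$$
By (4) and Cauchy–Schwarz, $\sum_t|r_t(0)|\le CL$ within a block. The first term of (3) is $h(0)b$ for $z_0$, and is zero for later block outputs. By Minkowski's inequality, each block output has root-mean-square weight at most $CLF$.

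A state within a block adds at most $CLF$ to the root-mean-square weight of that block's input. These constants do not depend on $C_1$. Taking $C_1$ large completes the induction.

*The output.* The same expansion holds for $Y$, with the errors in block $j$ multiplied by $r_t\cdot(P_j\circ g)$. By (4) and (5),
$$x^2\sum_t|\rho_t(x)|^2\le C\kappa^2N\min(x^2,\lambda^2).$$
The first inequality in (7) now gives both variance bounds. Parseval's identity gives $\sum_j|c_j|\le\kappa\sqrt M$, so $\mathbb E\Lambda(Y)^2\le\kappa^2Mm\le C\kappa^2NLF^2$.

*Time.* A surviving trial costs $m\ge L$ draws and creates one term, which occurs in $O(L)$ lists. The number of draws therefore dominates the running time.

By (6) and Markov's inequality, $\sum_t\|w_t-\mathbb Ew_t\|^2\le N$ except with probability $1/s$. In that case $\sum_t\|w_t\|^2\le4N$. By Lemma 2(d), the conditional expected costs of all trials then sum to at most $NR(5+\log_2m)$.

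The actual cost minus this sum is a martingale. Its variance is at most $mNR(3+\log_2m)$, since each trial costs at most $m$. By Chebyshev's inequality it exceeds $NR(3+\log_2m)$ with probability at most $m/(NR)\le1/s$. Finally, $NR=O(s(NL)^2F^4)$. ∎

## 4. Decomposing a polynomial into chains

Near zero, $p$ varies on the scale $1/d$, and we need long blocks. Near $\pm1$, it may vary on the scale $1/d^2$, but short blocks suffice. In both regions $NL$ is about $d^2$.

**Lemma 5.** Let $0<\eta<1/2$. In time $\tilde O(d^4)$ we can construct $O(\log d)$ chains whose values sum to within $\eta$ of $p$ on $[-1,1]$. Each satisfies
$$\kappa=\tilde O(1),\qquad L\lambda=\tilde O(1),\qquad NL=\tilde O(d^2).$$
If $p$ is interior, each also satisfies $N=\tilde O(d)$. Here $\tilde O$ hides powers of $\log(d/\eta)$.

*Proof.* Put $k=\lceil C_3\log(d/\eta)\rceil$. Call $f$ *$D$-smooth* if $\|f^{(j)}\|_\infty\le CD^j$ for $0\le j\le k$. By Leibniz's rule, smoothness parameters add under products. We use three standard facts.

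(i) *Cutoffs.* For a closed set $E$ and a margin $a$, there is an $O(k/a)$-smooth function with values in $[0,1]$ that equals $1$ on $E$ and vanishes outside its $a$-neighbourhood. To construct it, convolve the indicator of the $a/2$-neighbourhood with $k+1$ centred uniform densities of width $a/(k+1)$.

(ii) *Jackson's theorem* [Ch66]. For $n\ge2k$, a $D$-smooth function has a degree-$n$ polynomial approximation on $[-2,2]$ with error $C(CD/n)^k$. The same holds for periodic functions and trigonometric polynomials. Interpolation at Chebyshev or equispaced nodes loses a factor $O(\log n)$. Thus, for all functions below, interpolation of degree $O(D+k)$ has error at most $\eta'=\operatorname{poly}(d,k)2^{-k}$.

(iii) *Derivatives of $p$.* The Bernstein–Walsh inequality states that $|p(z)|\le|z+\sqrt{z^2-1}|^d$, for the branch of modulus at least $1$. It gives $|p|\le C$ within distance $1/d$ of $[-\frac12,\frac12]$, and within distance $1/d^2$ of $[-1,1]$. By Cauchy's estimates, $p$ is $O(kd)$-smooth on $[-\frac12,\frac12]$. It is $O(kd^2)$-smooth on $[-1-a,1+a]$ for $a=1/(2d^2)$. An interior $p$ is $O(kd)$-smooth on this interval with $a=1/4$.

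*The partition.* Let $\chi_\mu$ be the cutoff of $[-\mu,\mu]$ with margin $\mu$. Let $\chi$ be the cutoff of $[-1,1]$ with the margin $a$ from (iii). Let $\mu_0$ be the power of two in $(1/(4d),1/(2d)]$. On $[-1,1]$,
$$p=p\chi_{\mu_0}+\sum_{\substack{\mu\text{ a power of two}\\ \mu_0\le\mu\le1/8}}p\,(\chi_{2\mu}-\chi_\mu)+p\,(1-\chi_{1/4})\chi.$$

The first piece is $O(kd)$-smooth, bounded by $1$, and supported in $|x|\le2\mu_0$. Let $h$ be its interpolant divided by $1+\eta'$. This gives a chain with $g=0$, $P=1$, $M=1$, $L=\lceil Ck/\mu_0\rceil$ and $\lambda=7\mu_0$.

Every other piece $f$ is supported in a set $E=\{\mu\le|x|\le5\mu\}$ and is $D$-smooth for some $D\ge k/\mu$. There are two cases:
$$D=O(kd),\ \ \mu\ge\frac1{4d};\qquad\text{or}\qquad D=O(kd^2),\ \ \mu=\frac14.\tag{8}$$
For interior $p$, only the first case is needed.

*The outer polynomials.* Extend $\theta\mapsto f(2\mu\theta)$ periodically from $[-\pi,\pi]$. By (ii), it is within $\eta'$ of $P^+(e^{i\theta})+P^-(e^{-i\theta})$, where $P^\pm$ have degree less than some $M=O(\mu D)$.

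A consecutive portion of a Fourier sum is a convolution with a modulated Dirichlet kernel. Hence every tail of $P^\pm$ is $O(\log(2M))$ on the unit circle. By the maximum principle, this also holds on the disc.

*The inner polynomials.* Let $h^\circ$ be the cutoff of $E$ with margin $\mu/4$. Let $g^\circ$ be $e^{ix/(2\mu)}$ times the cutoff of $\operatorname{supp}h^\circ$ with margin $\mu/4$. Both are $O(k/\mu)$-smooth and supported in $\mu/2\le|x|\le5.5\mu$. By construction,
$$\big|h^\circ\,\big(P^+(g^\circ)+P^-(\overline{g^\circ})\big)-f\big|\le\eta'.$$
Take interpolants $\tilde h,\tilde g$ of $h^\circ,g^\circ$ of degree $L=\lceil Ck/\mu\rceil$, and put
$$h=\frac{\tilde h}{1+\eta'},\qquad g=\frac{\tilde g-\tilde g(0)}{1+2\eta'}.$$
On $[-2,2]$, these are bounded by $1$ and lie within $4\eta'$ of $h^\circ,g^\circ$. Thus $(h,g,P^+)$ and $(h,\bar g,P^-)$ are chains with $\lambda=7\mu$. The replacement changes their values by $O(\kappa M^2\eta')$. For large $C_3$, the total error is at most $\eta$.

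Finally, $L\lambda=O(k)$, $N=O(kD)$ and $NL=O(k^2D/\mu)$. The claimed parameters follow from (8). There are $\tilde O(d^2)$ interpolation nodes, so direct computation of the coefficients takes time $\tilde O(d^4)$. ∎

## 5. Proof of the upper bounds

Run Proposition 4 independently for each chain, and let $\hat y$ be the sum of the outputs. For some $\ell=\operatorname{polylog}(dF/\eta)$,
$$\|\mathbb E\hat y-y\|\le\eta,\qquad \mathbb E\|\hat y-\mathbb E\hat y\|^2\le\ell/s,\qquad \mathbb E\Lambda(\hat y)^2\le\ell d^2F^2.\tag{9}$$
The time is at most $\ell sd^4F^4$, except with probability $\ell/s$. We abort any run that exceeds its time bound and count this as an error. Write $\Lambda=\Lambda(\hat y)$.

**Entries.** Take $\eta=\varepsilon/4$ and $s=C\ell/\varepsilon^2$. Then apply Maurey's sampling argument: replace $\hat y$ by the average of $\lceil C\ell d^2F^2/\varepsilon^2\rceil$ copies of $\Lambda V$, with $\Gamma=\Lambda$. This adds mean squared error at most $\varepsilon^2/C$. Markov's inequality gives the required accuracy, and the output has the stated sparsity.

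**Overlap.** Take $\eta=\varepsilon/4$. For each chain use its own value $s=\ell'(1+\lambda^2/(F\varepsilon)^2)$, where $\ell'$ is a sufficiently large polylogarithm. The covariance bound in Proposition 4 gives $\operatorname{Var}(u^*\hat y)\le\varepsilon^2/1000$. A chain costs
$$\tilde O\big((NL)^2F^4+N^2(L\lambda)^2F^2/\varepsilon^2\big).$$
By Lemma 5, this is the claimed time in both the general and the interior case.

To estimate $u^*\hat y$, average $u^*X$ over $\lceil C\ell d^2F^2/\varepsilon^2\rceil$ trials on $\hat y$, with $m=1$ and $\Gamma=\Lambda$. Lemma 2(b), (9) and Chebyshev's inequality finish the proof.

**Sampling.** Take $\eta=\delta\gamma$ and $s=\ell/(\delta\gamma^2)$. For a set $I$ of indices, put $\pi_I(v)=\|v_I\|^2/\|v\|^2$, with $\pi_I(0)=0$. Its gradient and Hessian, in real coordinates, have norms at most $C/\|v\|$ and $C/\|v\|^2$. Therefore
$$|\pi_I(y+e)-\pi_I(y)-\langle\nabla\pi_I(y),e\rangle|\le C\|e\|^2/\|y\|^2.$$
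This follows from Taylor's theorem if $\|e\|\le\|y\|/2$, and from the triangle inequality otherwise. Take $e=\hat y-y$ and use (9). The linear term has mean $O(\eta/\gamma)$, so
$$|\mathbb E\pi_I(\hat y)-\pi_I(y)|\le C\delta\quad\text{for every }I.$$

It remains to sample from $\hat y$. Repeat trials with $\Gamma=\Lambda$ and $m=\Theta(\ell d^2F^2/(\delta\gamma^2))$ until one survives, and output its index. Except with probability $O(\delta)$, we have $\|\hat y\|\ge\gamma/2$ and $\Lambda^2\le\ell d^2F^2/\delta$.

On this event, Lemma 2(a) bounds the additional total variation error by $4\Lambda^2/(m\gamma^2)$, which has mean $O(\delta)$. Lemma 2(a,d) and Wald's identity bound the expected cost by $m+4(1+\log_2m)\Lambda^2/\gamma^2=\tilde O(m)$. Trials are independent and cost at most $m$, so every further $\tilde O(m)$ work succeeds with probability at least $1/2$. Thus $\tilde O(m)\log(1/\delta)$ work suffices except with probability $\delta$. Rescaling $\delta$ completes the proof. ∎

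## 6. Lower bounds for entries, sampling and precision

Auxiliary notation starts afresh here. As in [CHKO26], all entry magnitudes in our instances are fixed, and only signs are hidden. Norm queries and samples then reveal nothing. It suffices to consider deterministic algorithms that read $Q$ distinct signs of a random instance. The dimension parameter $n$ tends to infinity with everything else fixed. The instances satisfy $\|A\|\le1$ with probability tending to one.

### 6.1 Entries and sampling

The use of a Hadamard block to read out hidden signs also follows [CHKO26].

Fix a small absolute constant $\theta>0$, and put $j=\lfloor d/2\rfloor$. Define
$$p(x)=\sin^2(j\arcsin(x/2))=\tfrac12\big(1-T_j(1-x^2/2)\big),\qquad x_*=2\sin(\theta/j).$$
This polynomial is even and interior, with $p(0)=0$ and $p(x_*)=c_0:=\sin^2\theta$. Let $K$ be the largest power of two with $(2K+1)x_*^2\le F^2$. Then $K=\Theta(d^2F^2)$, and a small $\theta$ makes $K$ exceed any required constant.

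Choose $\sigma\in\{\pm1\}^K$ uniformly. Let $W\in\{\pm1\}^{n\times K}$ have conditionally independent entries with $\mathbb EW_{ia}=\mu\sigma_a$, where $\mu^2K\le1$. Let $H$ be a $K\times K$ Hadamard matrix with entries $\pm1$. Put $g=2+\mu^2(K-1)$ and
$$B=\begin{pmatrix}W/\sqrt n\\ H/\sqrt K\end{pmatrix},\qquad A=(x_*)\oplus\frac{x_*}{\sqrt g}\begin{pmatrix}0&B\\B^T&0\end{pmatrix}.$$
Then $\|A\|_F\le F$. For $0\le\gamma\le c_0/2$, let $b$ have first coordinate $b_0=\gamma/c_0$, with its remaining mass spread equally over the rows of $W$.

As $n\to\infty$, we have $W^T\mathbf 1/n\to\mu\sigma$ and $B^TB\to(2-\mu^2)I+\mu^2\sigma\sigma^T$. The limiting matrix has top eigenvector $\sigma$, with eigenvalue $g$. Hence, in norm and in probability,
$$y=\gamma e_0+\rho\mu B\sigma+o(1),\qquad \rho=\frac{\sqrt{c_0^2-\gamma^2}}g\in[c_0/4,c_0/2].$$
In the limit, the entry of $y$ at row $i$ of $H$ is $\rho\mu Z_i/\sqrt K$, where $Z=H\sigma$.

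The likelihood of a transcript factors over the columns of $W$. The coordinates of $\sigma$ therefore remain independent under the posterior. Their mean $\bar\sigma$ is a martingale. Reading a sign $w$ in column $a$ changes only $\bar\sigma_a$, and changes it by
$$\frac{w\mu(1-\bar\sigma_a^2)}{1+w\mu\bar\sigma_a},$$
which has magnitude at most $2\mu$. Under the posterior, $Z_i$ has mean $(H\bar\sigma)_i$ and variance $K-\|\bar\sigma\|^2$. When this variance is at least $K/2$, the Berry–Esseen theorem approximates its distribution function by the corresponding Gaussian one to within $C/\sqrt K$.

**Entries.** Take $\gamma=0$ and $\mu\sqrt K=1600\varepsilon/c_0$. Request the entry at a uniformly random row $i$ of $H$. By Markov's inequality, a correct algorithm estimates $Z_i$ to within $4\varepsilon/(\rho\mu)\le\sqrt K/100$ with probability at least $0.8$.

Suppose $Q\le K/(80\mu^2)$. Then $\mathbb E\|\bar\sigma\|^2\le4\mu^2Q\le K/20$, so the posterior variance is at least $K/2$ with probability at least $0.9$. In that case every interval of length $\sqrt K/50$ has posterior probability at most $0.1$. The success probability is thus at most $0.2$, a contradiction. Hence $Q=\Omega(K^2/\varepsilon^2)$.

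**Sampling.** Take $\mu^2K=6400\,\delta\gamma^2/c_0^2$. The promise holds because $y_0=\gamma$. For small $\delta$, the limiting target distribution gives the rows of $H$ total probability
$$\tau=\frac{\rho^2\mu^2K}{\gamma^2+g\rho^2\mu^2K}\ge200\delta.$$
Row $i$ has probability $\tau Z_i^2/K^2$. Let $\mathcal E$ be the event that the output is a row $i$ of $H$ with $|Z_i|\le\sqrt K/8$. For large $n$, a correct sampler has $\Pr(\mathcal E)\le\tau/64+2\delta$. It outputs a row of $H$ with probability at least $\tau-2\delta$.

Suppose $Q\le K/(16\mu^2\log(2K/\delta))$. Azuma's inequality and a union bound give $\|H\bar\sigma\|_\infty\le\sqrt{K/2}$, except with probability $\delta$. This also implies $\|\bar\sigma\|^2\le K/2$. For such transcripts, Berry–Esseen shows that $|Z_i|\le\sqrt K/8$ has posterior probability at least $1/32$, for every $i$.

Thus $\Pr(\mathcal E)\ge(\tau-3\delta)/32$. The two bounds force $\tau\le134\delta$, a contradiction. Hence $Q=\Omega(K^2/(\delta\gamma^2\log(K/\delta)))$. ∎

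### 6.2 The precision terms for overlaps

Let $|x|<1$. Let $W$ be a symmetric $n\times n$ sign matrix whose entries on and above the diagonal are independent with mean $x/F$. Put $A=FW/n$ and $b=u=\mathbf 1/\sqrt n$. Then $\|A\|_F=F$ and $\|A-xbb^T\|\to0$ in probability. Hence $u^Tp(A)b\to p(x)$.

If $|p(x)-p(x')|>3\varepsilon$, an overlap algorithm distinguishes $x$ from $x'$. Since $F\ge2$, each query contributes $O((x-x')^2/F^2)$ to the relative entropy between the two transcript laws. Pinsker's inequality gives $Q=\Omega(F^2/(x-x')^2)$.

- In the general case, take $p=T_d$, $x=\cos(\pi/(2d))$ and $x'=\cos((\pi/2-4\varepsilon)/d)$. Then $|x-x'|=O(\varepsilon/d^2)$.
- In the interior case, let $j$ be the largest odd integer at most $d$. Take $p(x)=\sin(j\arcsin(x/2))$, $x=0$ and $x'=2\sin(4\varepsilon/j)$. Then $|x-x'|=O(\varepsilon/d)$.

In both cases $|p(x)-p(x')|=\sin4\varepsilon>3\varepsilon$. ∎

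## 7. A quartic lower bound for a single overlap

We prove the remaining bound $\Omega(d^4F^4/\log^{18}(dF))$, for interior $p$ and error $1/4$. The instance hides a path of random vectors from $b$ to $\pm u$. A polynomial can follow the path, while the algorithm's information decays exponentially along it.

### The instance

For a large constant $C_4$, put
$$k=\lceil3\log_2(dF)\rceil,\qquad \alpha=\frac{C_4k^4}d,\qquad K=\Big\lfloor\frac{F^2}{4\alpha^2(k+1)}\Big\rfloor,\qquad \mu^2=\frac1{Kk^2}.$$
The hypothesis $d\ge C\log^4(dF)$ ensures that $\alpha\le1/3$ and that $dF$ is large. We have $K=\Theta(d^2F^2/k^9)$ and $k=\Theta(\log K)$. We show that $Q=K^2$ queries do not suffice. Below, $o(1)$ refers to $dF\to\infty$, with $n$ sufficiently large.

There are layers $0,\dots,k$ of $K$ coordinates each. Let $\sigma=(\sigma_0,\dots,\sigma_k)$, where $\sigma_0=\mathbf 1$ and $\sigma_k=\omega\mathbf 1$. The sign $\omega$ and all signs in the other layers are independent and uniform.

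For each $j=0,\dots,k+1$, create $n$ rows supported on those of the layers $j-1,j$ that exist. On its support, row $i$ has entries
$$X_{ia}=G_{ia}+\mu z_i\sigma(a),$$
where all $G_{ia}$ and $z_i$ are independent standard Gaussians. Let $W=\operatorname{sign}(X)$ on these supports, and $W=0$ elsewhere. Put
$$A=\frac\alpha{\sqrt n}\begin{pmatrix}0&W\\W^T&0\end{pmatrix}.$$
Then $\|A\|_F^2=4\alpha^2(k+1)K\le F^2$. Let $f_j=\sigma_j/\sqrt K$, supported on layer $j$, and let $f_{-1}=f_{k+1}=0$. Take $b=f_0$ and $u=\omega f_k$. Both are fixed, known vectors.

### The overlap reveals $\omega$

Put $\nu=\frac2\pi\arcsin\frac{\mu^2}{1+\mu^2}$, so that $\nu K=\Theta(k^{-2})$. The formula for correlations of Gaussian signs gives
$$\frac{W^TW}n\to2(1-\nu)I+\nu K\sum_{j=0}^{k+1}(f_{j-1}+f_j)(f_{j-1}+f_j)^T.$$
The limit has norm at most $4$, so $\|A\|\le1$ with probability tending to one.

On the span of the $f_j$, the limit is a multiple of $I$ plus $\nu K$ times the adjacency matrix of a path. The path has eigenvalues $2\cos(i\pi/(k+2))$ for $1\le i\le k+1$. Its unit eigenvectors satisfy $v_i(k)=(-1)^{i+1}v_i(0)$. The corresponding limiting singular values $t_i$ of $A$ are separated by $\Omega(\alpha/k^4)$.

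There is therefore an even function, bounded by $1$ and $O(k^4/\alpha)$-Lipschitz, with value $(-1)^{i+1}$ at $t_i$. For large $C_4$, Jackson's theorem approximates it within $1/3$ on $[-2,2]$ by an even polynomial of degree at most $d$. Let $p$ be $3/4$ times this polynomial. Then $p$ is interior, and
$$\omega\,u^Tp(A)b\to\sum_iv_i(0)^2(-1)^{i+1}p(t_i)\ge\tfrac12.$$
An overlap estimate with error $1/4$ thus determines $\omega$.

### The posterior has weak interactions

We strengthen the algorithm by letting each query reveal $X_{ia}$. Suppose $q_i$ entries of row $i$ have been read. Let $x_i$ be the vector of these entries, with zeros elsewhere. Put $c_q=\mu^2/(1+\mu^2q)$.

Integrating out $z_i$ shows that the likelihood of this row is proportional to $\exp(c_{q_i}\langle x_i,\sigma\rangle^2/2)$. Adaptivity does not change this formula. The posterior on the allowed $\sigma$ is therefore proportional to $\exp(\sigma^TJ\sigma/2)$, where
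$$J=\operatorname{off}\Big(\sum_ic_{q_i}x_ix_i^T\Big).$$
Here $\operatorname{off}$ deletes the diagonal. The matrix $J$ is block tridiagonal with respect to the layers.

**Lemma 6.** After $Q=K^2$ adaptive queries, $\|J\|=o(1)$ with probability $1-o(1)$.

*Proof.* Suppose query $t$ reveals the value $\zeta_t$ at coordinate $a_t$. Let $\xi_t$ be the previously revealed part of that row, and let $q(t)$ be its number of entries. Put $\Xi=\sum_t\xi_t\xi_t^T$. We first show that, with probability $1-o(1)$,
$$\|\Xi\|\le CK^2\log^2K,\qquad \max_a\sum_{t:a_t=a}\big(\|\xi_t\|^2+\langle\sigma,\xi_t\rangle^2\big)\le CK^2\log K.\tag{10}$$

Label the at most $Q$ rows that are read in order of first use. Their values $z_i$ are independent standard Gaussians. Conditionally on $\sigma$ and all $z_i$, the successively queried noises $G_{ia}$ are also independent standard Gaussians.

Gaussian tail bounds and a union bound give the following with probability $1-o(1)$:

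- all these variables are $O(\sqrt{\log K})$;
- in each row, the sum of the first $q$ queried values $\sigma(a)G_{ia}$ is $O(\sqrt{q\log K})$, for every $q$.

In particular, the signal part of every row read has norm at most $\mu|z_i|\sqrt{2K}\le1$. It follows that $\|\xi_t\|^2+\langle\sigma,\xi_t\rangle^2\le Cq(t)\log K$. Queries with $a_t=a$ concern distinct rows, so their values $q(t)$ sum to at most $Q$. This proves the second part of (10).

For the first part, let $G_i^{(q)}$ be the vector of the first $q$ queried noises in row $i$, or all of them if there are fewer. Fix $q$, a set $I$ of labels, and a unit vector $v$. The exponential supermartingale gives, for any real $\beta_i$,
$$\mathbb E\exp\Big(\sum_{i\in I}\beta_i\langle v,G_i^{(q)}\rangle\Big)\le\exp\Big(\frac12\sum_{i\in I}\beta_i^2\Big).$$
Averaging over independent $\beta_i\sim N(0,1/2)$ gives
$$\mathbb E\exp\Big(\frac14\sum_{i\in I}\langle v,G_i^{(q)}\rangle^2\Big)\le2^{|I|/2}.$$
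Take a union bound over $1\le q\le2K$, over the at most $(Q+1)^{Q/q}$ sets with $|I|\le Q/q$, and over a $1/4$-net of at most $9^{(k+1)K}$ unit vectors. With probability $1-o(1)$, all such $q,I$ satisfy
$$\Big\|\sum_{i\in I}G_i^{(q)}G_i^{(q)T}\Big\|\le C\Big(\frac Qq\log K+kK\Big).$$
The queries with $q(t)=q$ concern at most $Q/q$ rows, one query per row. Their signal parts add only $O(Q/q)$ to this bound, after adjusting the constant. Summing over $q$ proves (10).

Now put $B_t=\xi_te_{a_t}^T+e_{a_t}\xi_t^T$. Since $c_q-c_{q+1}=c_qc_{q+1}$, query $t$ changes $J$ by
$$c_{q+1}\zeta_tB_t-c_qc_{q+1}\operatorname{off}(\xi_t\xi_t^T),\qquad q=q(t).$$
The second terms sum to a matrix of norm at most $2\mu^4\|\Xi\|=o(1)$.

Given $\sigma$ and the past, $\zeta_t$ is Gaussian with mean $c_q\sigma(a_t)\langle\sigma,\xi_t\rangle$ and variance $1+c_q\le2$. By Cauchy–Schwarz, these means contribute a matrix of norm at most
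$$2\mu^4\|\Xi\|^{1/2}\Big(\max_a\sum_{t:a_t=a}\langle\sigma,\xi_t\rangle^2\Big)^{1/2}=o(1).$$

The remainder is a martingale $\sum_tg_tD_t$, where the $g_t$ are conditionally standard Gaussian and the $D_t$ are predictable symmetric matrices. Tropp's inequality for adapted sequences [Tr11] gives
$$\Pr\Big(\Big\|\sum_tg_tD_t\Big\|\ge r,\ \Big\|\sum_tD_t^2\Big\|\le v\Big)\le2(k+1)K\,e^{-r^2/(2v)}.$$
Here $D_t^2\preceq2\mu^4B_t^2$ and $B_t^2=\xi_t\xi_t^T+\|\xi_t\|^2e_{a_t}e_{a_t}^T$. By (10), we may take $v=C\mu^4K^2\log^2K=O(\log^{-2}K)$. The martingale therefore has norm $O(\log^{-1/2}K)$ with probability $1-o(1)$. ∎

### Information decays along the path

The next proof uses the Hubbard–Stratonovich transformation under a spectral norm condition, as in Bauerschmidt and Bodineau [BB19].

**Lemma 7.** Let $J$ be symmetric and block tridiagonal, with $\|J\|\le1/20$. Let $m(h)$ be the mean of the distribution on sign vectors proportional to $\exp(\sigma^TJ\sigma/2+h^T\sigma)$. Put $\|v\|_*^2=\sum_j4^j\|v_j\|^2$, where $v_j$ is block $j$. Then
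$$\|m(h)-m(\tilde h)\|_*\le2\|h-\tilde h\|_*.$$

*Proof.* Replacing $J$ by $\tilde J=J+I/15\succ0$ does not change the distribution. Splitting $\tilde J$ into its three block diagonals bounds its operator norm for $\|\cdot\|_*$ by $(2+1+\frac12)\|\tilde J\|\le\frac12$.

Given $\sigma$, draw $\phi\sim N(\tilde J\sigma,\tilde J)$. Then $m(h)=\mathbb E\tanh(\phi+h)$, coordinatewise. The density of $\phi$ is proportional to
$$\exp(-\phi^T\tilde J^{-1}\phi/2)\prod_a\cosh(\phi_a+h_a).$$
It is stationary for the Langevin diffusion
$$d\phi=\big(-\phi+\tilde J\tanh(\phi+h)\big)\,dt+(2\tilde J)^{1/2}\,d\mathcal B_t.$$
Run stationary diffusions for $h$ and $\tilde h$ with the same Brownian motion. Their difference satisfies $\Delta'=-\Delta+\tilde JD(\Delta+h-\tilde h)$, where $D$ is diagonal with entries in $[0,1]$. Grönwall's inequality gives
$$\|\Delta(t)\|_*\le e^{-t/2}\|\Delta(0)\|_*+\|h-\tilde h\|_*.$$
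Also $\|m(h)-m(\tilde h)\|_*\le\mathbb E\|\Delta(t)\|_*+\|h-\tilde h\|_*$, because $\tanh$ is $1$-Lipschitz. Let $t\to\infty$. ∎

### Completing the proof

Fix a transcript with $\|J\|\le1/20$, and apply Lemma 7 to layers $1,\dots,k-1$. Layer $0$ exerts the field $h=J_{1,0}\mathbf 1$ on layer $1$. Layer $k$ exerts the field $\omega h'$ on layer $k-1$, where $h'=J_{k-1,k}\mathbf 1$. Both fields have norm at most $\sqrt K$.

Let $Z(\cdot)$ be the partition function as a function of the field. The posterior odds of $\omega=1$ are $Z(h+h')/Z(h-h')$. Since $m=\nabla\log Z$ is odd,
$$\left|\log\frac{Z(h+h')}{Z(h-h')}\right|=\left|\int_{-1}^1\big\langle h',\,m(h+th')-m(th')\big\rangle\,dt\right|\le16K2^{-k}=o(1).$$
By Lemma 6, an algorithm making $K^2$ queries guesses $\omega$ with probability at most $1/2+o(1)$. It therefore cannot estimate the overlap. Since $K^2=\Theta(d^4F^4/\log^{18}(dF))$, Theorem 1 follows. ∎

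**Scope.** The lower bounds count worst-case SQ queries. They do not address data structures built by arbitrary preprocessing, or the expected time of a sampler. I have not optimized the logarithmic factors or the condition $d\ge C\log^4(dF)$.
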